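\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\heading}[1]{\refstepcounter{section}
\begin{center}{\bf \thesection .\ #1}\end{center}}
\newcommand{\subheading}[1]{\begin{center}{\em #1}\end{center}}
\newcommand{\eop}{\hfill $\Box$\medskip}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\cc}{{\bf C}}
\newcommand{\rr}{{\bf R}}
\newcommand{\qq}{{\bf Q}}
\newcommand{\zz}{{\bf Z}}
\newcommand{\pp}{{\bf P}}
\newcommand{\Jj}{{\cal J}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\adim}{\operatorname{alg.dim}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{K\"ahler manifolds dominated by no projective manifold}

A closed oriented manifold $Y$ {\em dominates} another one $X$ of the same
dimension if there is a continuous map $f:Y\rightarrow X$ of nonzero degree.
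In that case
$$
f^{\ast}: H^{\ast}(X,\qq )\rightarrow H^{\ast}(Y,\qq )
$$
is injective, so $Y$ is at least as complicated as $X$. One can therefore test a
class of manifolds by asking what its members dominate. For compact K\"ahler
manifolds this point of view goes back to Siu's rigidity theorem \cite{Siu} and
to Carlson and Toledo \cite{CT}. The obstructions which come from harmonic maps,
like the formality obstruction of \cite{MSZ}, apply equally to K\"ahler and to
projective $Y$.

Kodaira's problem asked whether these two classes of manifolds coincide up to
deformation. They do in dimension two \cite{Kodaira} and in dimension three
\cite{Lin}. In dimension four Voisin \cite{V1} constructed compact K\"ahler
manifolds which don't have the cohomology ring of a projective manifold. Her
argument starts from an isomorphism of rings, and it leaves room for a weaker
positive answer.

\medskip
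\noindent
{\bf Question:} Is every compact K\"ahler manifold dominated by a projective
manifold?
\medskip

We show here that the answer is no, in every dimension at least four. The
example is Voisin's own fourfold $X$, a blow-up of the square of a
two-dimensional complex torus. The main result is Theorem \ref{main}. It says
that if the rational cohomology ring of $X$ embeds in that of a compact K\"ahler
manifold $Y$, of any dimension, then $Y$ maps holomorphically onto a
four-dimensional torus which has no nonconstant meromorphic functions. In
particular $Y$ is not projective. It follows that $X$ is not a homotopy retract
of a projective manifold, and that no compact K\"ahler manifold mapping
holomorphically onto $X$ has the homotopy type of a projective manifold.

The difficulty is that a subring of $H^{\ast}(Y,\qq )$ has no reason to respect
the Hodge decomposition. What we use instead is the pair of relations satisfied
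by the exceptional class $\varepsilon$ on a surface blown up at a point,
$$
\varepsilon \cdot H^1 = 0, \qquad \varepsilon ^2 = -[{\rm point}].
$$
It turns out that when the surface is a torus, these relations can hold in the
cohomology of a K\"ahler manifold $Y$ only if the classes of degree one come from
a holomorphic map of $Y$ to a surface. This is Theorem \ref{factor}, an analogue
in dimension two of the theorem of Siu and Beauville on maps to curves of genus
at least two (see the appendix to \cite{Catanese}).

We collect the Hodge theory we need in \S 1. The main new step is a positivity
argument, given in \S 2, and in \S 3 we apply it to the blown-up torus. Then in
\S 4 we describe $X$, state the theorem and draw its consequences. The proof is
in \S 5. An appendix recalls why the tori involved are not algebraic.

Here is some related work. The closest is \cite{V1}. It contains the
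construction of $X$ and the idea of recovering an endomorphism from four
subspaces, and we use both. It also contains Deligne's extension of the result to
rational coefficients and to products of $X$ with simply connected spaces; see
\cite{V3} for more on products and projective bundles. Voisin later gave examples,
in higher dimensions, with no smooth bimeromorphic model of projective homotopy
type \cite{V2}, and examples with no projective specialization \cite{V4}. None of
these results treats an arbitrary ring containing $H^{\ast}(X,\qq )$, and to my
knowledge the question above has not been answered before. Two recent preprints
go in the positive direction. Jiang and Li \cite{JL} show that every K\"ahler
group is the fundamental group of a projective manifold, and Hacon and Wang
\cite{HW} show that minimal K\"ahler varieties have algebraic approximations. Our
result says that for $X$, passing to a manifold lying above it never helps. We
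don't use either preprint.

\subheading{Notation}

Manifolds are connected, and dimensions of complex spaces are complex
dimensions. Cohomology has coefficients in $\qq$ unless others are indicated, and
homomorphisms of cohomology rings are graded. We write $\adim Y$ for the
transcendence degree of the field of meromorphic functions on $Y$.

\heading{Basic facts about K\"ahler classes}

Let $Z$ be a compact K\"ahler manifold of dimension $m$, and $\omega$ a K\"ahler
class on it. The first three statements below can be found in Chapters 6 and 7 of
\cite{Vbook}.

\medskip
\noindent
(A) {\em Hodge index theorem.} If $m\geq 2$, the form
$q(x,y)=\int _Z xy\,\omega ^{m-2}$ on $H^{1,1}(Z,\rr )$ is nondegenerate and has
exactly one positive eigenvalue.

\medskip
\noindent
(B) {\em Hodge-Riemann relation in degree four.} If $m\geq 4$, and if
$p\in H^{2,2}(Z,\rr )$ is nonzero and satisfies $p\,\omega ^{m-3}=0$, then
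$\int _Zp^2\omega ^{m-4}>0$.

\medskip
\noindent
(C) If $g:Z\rightarrow Z'$ is a surjective holomorphic map of compact K\"ahler
manifolds, then $g^{\ast}$ is injective. It respects the Hodge decomposition, so a
class on $Z'$ is of type $(r,s)$ as soon as its pullback is.

\medskip
\noindent
(D) {\em Resolution.} Let $W\subset Z$ be an irreducible closed analytic subset.
There are a compact K\"ahler manifold $W'$, a surjective holomorphic map
$\nu :W'\rightarrow W$ which is an isomorphism over a dense Zariski open subset,
and an effective real divisor $D$ on $W'$ (possibly zero), such that
$\nu ^{\ast}\omega -[D]$ is a K\"ahler class.

\medskip

For (D), use Hironaka's embedded resolution \cite{BM}. The strict transform $W'$
of $W$ is smooth after finitely many blow-ups of $Z$, along smooth centers lying
over the singular locus of $W$. At each step the pullback of a K\"ahler class,
minus a small positive multiple of the exceptional divisor, is again K\"ahler
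(\cite{Vbook}, \S 3.3). Restrict the resulting class to $W'$, which is not
contained in any of the exceptional divisors.

We use (A) in the following form.

\begin{lemma}
\label{index}
Suppose $m\geq 2$. Let $b:Z\rightarrow A$ be a nonconstant holomorphic map to a
complex torus, and $N$ a K\"ahler class on $A$. If $x\in H^{1,1}(Z,\rr )$ satisfies
$x\cdot b^{\ast}N=0$, then $\int _Zx^2\omega ^{m-2}\leq 0$.
\end{lemma}
{\em Proof:}
The class $b^{\ast}N$ is represented by a semipositive form which is not
identically zero. Hence $q(b^{\ast}N,\omega )>0$, so that $b^{\ast}N\neq 0$, and
$q(b^{\ast}N,b^{\ast}N)\geq 0$. If $q(x,x)$ were positive, then $q$ would be
negative definite on $x^{\perp}$ by (A). But $x^{\perp}$ contains $b^{\ast}N$.
\eop

\subheading{Classes of degree one}

Let $Y$ be a compact K\"ahler manifold. The harmonic representative of a class in
$H^1(Y,\rr )$ has the form $\alpha +\overline{\alpha}$, where $\alpha$ is a
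holomorphic $1$-form. Suppose we are given a compact real torus $M$ and a
homomorphism $\rho :H^1(M,\zz )\rightarrow H^1(Y,\zz )$. Integrating harmonic
representatives gives a smooth map $h:Y\rightarrow M$ which induces $\rho$, and
which pulls back constant $1$-forms to harmonic ones. We call it the {\em harmonic
map} attached to $\rho$. Any continuous map inducing $\rho$ is homotopic to $h$.

If $K\subset H^1(Y)$ is a rational subspace, let $\widehat{K}$ be the smallest
rational sub-Hodge structure containing it. A morphism of rational Hodge
structures which vanishes on $K$ also vanishes on $\widehat{K}$. The lattice
$\widehat{K}\cap H^1(Y,\zz )$ defines a quotient $A_K$ of the Albanese torus of
$Y$. We obtain a holomorphic map
$$
a_K:Y\rightarrow A_K
$$
such that $a_K^{\ast}$ identifies $H^1(A_K,\zz )$ with this lattice.

\heading{Square roots of classes coming from a torus}

On a two-dimensional torus blown up at a point, the exceptional class kills all
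classes of degree one, and its square is a nonzero class pulled back from the
torus. The next proposition says that this is special to dimension two.

\begin{proposition}
\label{root}
Let $a:Y\rightarrow A$ be a holomorphic map from a compact K\"ahler manifold to a
complex torus, whose image has dimension $d\geq 3$. Suppose that
$e\in H^{1,1}(Y,\rr )$ satisfies
$$
e\cdot a^{\ast}H^1(A,\rr )=0, \qquad e^2=-a^{\ast}p_0
$$
for some $p_0\in H^4(A,\rr )$. Then $e^2=0$.
\end{proposition}

The idea is that $p_0$ is nonnegative on all subvarieties of a resolution of
$a(Y)$, but has degree zero with respect to one K\"ahler class. The proof takes
up the rest of this section.

Fix a K\"ahler class $N$ on $A$, and apply (D) to $W=a(Y)$. We get a map
$\nu :W'\rightarrow W\subset A$, an effective divisor $D$, and a K\"ahler class
$$
\kappa _0=\nu ^{\ast}N-[D]
$$
on $W'$. Put $p=\nu ^{\ast}p_0$.

Let $Z\subset W'$ be an irreducible closed analytic subset. The fiber product
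$Y\times _AZ$ is a closed analytic subset of the K\"ahler manifold $Y\times W'$,
and it maps onto $Z$. Choose an irreducible component which maps onto $Z$, and
resolve it by (D). This gives a compact K\"ahler manifold $\widetilde{Z}$ with
holomorphic maps
$$
j:\widetilde{Z}\rightarrow Y, \qquad g:\widetilde{Z}\rightarrow W',
$$
such that $g(\widetilde{Z})=Z$ and $a\circ j=\nu \circ g$. The class
$x=j^{\ast}e$ is real of type $(1,1)$. Since the cohomology of $A$ is generated in
degree one, the hypotheses give
\begin{equation}
\label{upstairs}
g^{\ast}p=-x^2, \qquad x\cdot g^{\ast}\nu ^{\ast}H^k(A,\rr )=0
\quad \mbox{for all } k>0.
\end{equation}

\begin{lemma}
\label{formal}
The class $p$ is of type $(2,2)$, and satisfies $p\cdot \nu ^{\ast}N=0$ and
$p^2=0$. If $p=0$ then $e^2=0$.
\end{lemma}
{\em Proof:}
Take $Z=W'$. Let $W^{\circ}\subset W$ be a dense Zariski open set over which $\nu$
is an isomorphism. For the component of $Y\times _AW'$ we may choose the closure
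of the part lying over $W^{\circ}$, which is a copy of $a^{-1}(W^{\circ})$. Then
both $g$ and $j$ are surjective, so $g^{\ast}$ and $j^{\ast}$ are injective by (C).
By (\ref{upstairs}) the class $g^{\ast}p=-x^2$ is of type $(2,2)$, and its products
with $g^{\ast}\nu ^{\ast}N$ and with $g^{\ast}\nu ^{\ast}p_0$ vanish. This proves
the first sentence. The second follows from $j^{\ast}(e^2)=-g^{\ast}p$.
\eop

\begin{lemma}
\label{positive}
For every K\"ahler class $\kappa$ on $W'$, and every irreducible closed analytic
subset $Z\subset W'$ of dimension $k\geq 2$, we have
$$
\int _Zp\,\kappa ^{k-2}\geq 0.
$$
\end{lemma}
{\em Proof:}
If $\nu (Z)$ is a point then $p|_Z=0$. So assume that $\nu \circ g$ is not
constant on $\widetilde{Z}$. Let $m=\dim \widetilde{Z}\geq k$, and choose a
K\"ahler class $\omega$ on $\widetilde{Z}$. For every $t>0$ the class
$g^{\ast}\kappa +t\omega$ is K\"ahler. By (\ref{upstairs}) and Lemma \ref{index},
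$$
0\leq -\int _{\widetilde{Z}}x^2(g^{\ast}\kappa +t\omega )^{m-2}
=\sum _{i=0}^{m-2}\binom{m-2}{i}\, t^i
\int _{\widetilde{Z}}g^{\ast}(p\,\kappa ^{m-2-i})\,\omega ^i .
$$
The class $p\,\kappa ^{m-2-i}$ has degree $2(m-i)$, so it restricts to zero on $Z$
when $i<m-k$. Dividing by $t^{m-k}$ and letting $t$ tend to zero, we get
$$
\int _{\widetilde{Z}}g^{\ast}(p\,\kappa ^{k-2})\,\omega ^{m-k}\geq 0.
$$
As $Z$ is irreducible, $H^{2k}(Z,\rr )$ has dimension one. Hence there is a
constant $v$ such that
$\int _{\widetilde{Z}}g^{\ast}(\gamma )\,\omega ^{m-k}=v\int _Z\gamma$ for every
$\gamma \in H^{2k}(Z,\rr )$. Taking $\gamma =\kappa ^k$ shows that $v>0$, because
$g$ has rank $k$ on a dense open set. The lemma follows.
\eop

\noindent
{\em Proof of Proposition \ref{root}:}
Consider the polynomial function
$$
F(\kappa )=\int _{W'}p\,\kappa ^{d-2}
$$
on $H^{1,1}(W',\rr )$. By Lemma \ref{positive} it is nonnegative on the K\"ahler
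cone. Write $D=\sum m_iD_i$ with $m_i>0$. The $D_i$ have dimension $d-1\geq 2$, so
Lemmas \ref{formal} and \ref{positive} give
$$
F(\kappa _0)=\int _{W'}p\cdot \nu ^{\ast}N\cdot \kappa _0^{d-3}
-\sum _im_i\int _{D_i}p\,\kappa _0^{d-3}\leq 0.
$$
The K\"ahler cone is open, so $F$ has a local minimum at $\kappa _0$ and its
differential vanishes there. Since $d\geq 3$, this says that
$$
\int _{W'}p\,\kappa _0^{d-3}\,y=0 \qquad \mbox{for all } y\in H^{1,1}(W',\rr ).
$$
The class $p\,\kappa _0^{d-3}$ is real of type $(d-1,d-1)$, so it is zero by
Poincar\'e duality. If $d=3$ this means that $p=0$. If $d\geq 4$ it means that $p$
is primitive, and then (B) together with $p^2=0$ gives $p=0$ again. By Lemma
\ref{formal}, $e^2=0$.
\eop

\heading{The blown-up torus}

Let $T$ be a complex torus of dimension two, let $\pi :S\rightarrow T$ be the
blow-up of the origin, and let $\varepsilon \in H^2(S)$ be the class of the
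exceptional curve. Choose an oriented basis $v_1,\ldots ,v_4$ of
$H^1(S,\zz )=H^1(T,\zz )$. The exceptional curve is simply connected and has
self-intersection $-1$, so
\begin{equation}
\label{relations}
\varepsilon \, v_i=0, \qquad \varepsilon ^2=-v_1v_2v_3v_4\neq 0 .
\end{equation}

\begin{theorem}
\label{factor}
Let $Y$ be a compact K\"ahler manifold, and let
$\varphi :H^{\ast}(S)\rightarrow H^{\ast}(Y)$ be a ring homomorphism which is
nonzero on $H^4(S)$. Put $K=\varphi (H^1(S))$, and let
$\theta _i=\alpha _i+\overline{\alpha}_i$ be the harmonic form representing
$\varphi (v_i)$.

\noindent
(i) At every point of $Y$, the holomorphic forms $\alpha _1,\ldots ,\alpha _4$ span
a space of dimension at most two.

\noindent
(ii) At every point where the real forms $\theta _1,\ldots ,\theta _4$ are linearly
independent, their common kernel is a complex subspace of the tangent space.

\noindent
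(iii) The image of $a_K:Y\rightarrow A_K$ has dimension two.
\end{theorem}
{\em Proof:}
Put $e=\varphi (\varepsilon )$. By (\ref{relations}) we have $e\cdot K=0$, and
$e^2$ is a nonzero element of $a_K^{\ast}H^4(A_K)$.

Suppose that (i) fails. Then three of the $\alpha _i$, say
$\alpha _1,\alpha _2,\alpha _3$, are independent on a dense open set. Let $\sigma$
be the holomorphic $2$-form which is the $(2,0)$-component of $e$. The
$(3,0)$-component of the relation $e\,\varphi (v_i)=0$ is
$$
\sigma \wedge \alpha _i=0.
$$
This is an identity of forms, since holomorphic forms inject into cohomology. At a
point where $\alpha _1,\alpha _2,\alpha _3$ are independent it makes $\sigma$ a
multiple of both $\alpha _1\wedge \alpha _2$ and $\alpha _1\wedge \alpha _3$. Thus
$\sigma =0$, and the rational class $e$ is of type $(1,1)$.

Multiplication by $e$ is now a morphism of rational Hodge structures, of bidegree
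$(1,1)$. It kills $K$, so it kills $\widehat{K}=a_K^{\ast}H^1(A_K)$. The $\alpha _i$
are pulled back from $A_K$, so the image of $a_K$ has dimension at least three.
Proposition \ref{root} gives $e^2=0$, a contradiction. This proves (i).

The common kernel of the $\alpha _i$ is a complex subspace, of real codimension at
most four by (i), and it is contained in the common kernel of the $\theta _i$. If
the latter has real codimension four, the two are equal. This proves (ii).

For (iii), multiply the $\theta _i$ by a positive integer so that their periods
are integral, and let $h:Y\rightarrow \rr ^4/\zz ^4$ be the resulting harmonic map.
The form $\theta _1\wedge \ldots \wedge \theta _4$ is not identically zero, so $h$
is a submersion somewhere. By Sard's theorem and the compactness of $Y$, the
preimage $U$ of the set of regular values is a nonempty open set. Let $F\subset U$
be a connected component of a fiber of $h$. By (ii) it is a compact complex
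submanifold of codimension two. The restriction map $H^1(Y)\rightarrow H^1(F)$ is
a morphism of Hodge structures which kills $K$, so it kills $\widehat{K}$. Thus
$a_K$ is constant on $F$. It follows that $a_K$ has rank at most two on $U$, hence
everywhere. Its image cannot be a curve or a point, since
$a_K^{\ast}H^4(A_K)\neq 0$.
\eop

Only (ii) is needed for the main theorem. Part (iii) gives the factorization
mentioned in the introduction.

\begin{corollary}
Let $f:Y\rightarrow S$ be a continuous map from a compact K\"ahler manifold, such
that $f^{\ast}$ is nonzero on $H^4(S)$. Then $\pi \circ f$ is homotopic to a map
which factors through a holomorphic surjection of $Y$ onto a compact analytic
surface, possibly singular.
\end{corollary}
{\em Proof:}
The map $H^1(T,\zz )\rightarrow H^1(Y,\zz )$ takes values in the lattice
$H^1(A_K,\zz )$. It therefore comes from a homomorphism of real tori
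$A_K\rightarrow T$, and $\pi \circ f$ is homotopic to the composition
$Y\rightarrow a_K(Y)\subset A_K\rightarrow T$.
\eop

{\bf Example:} The blow-up cannot be omitted. Let $E$ be an elliptic curve, and
map $Y=E^4$ to $T\cong (\rr /\zz )^4$ by the product of four surjective
homomorphisms $E\rightarrow \rr /\zz$. This map is injective on cohomology, but
$\widehat{K}$ is all of $H^1(Y)$, so the image of $a_K$ has dimension four.

\heading{The example}

We recall the construction of \cite{V1}. Let $\Gamma =\zz ^4$, and let $\psi$ be an
endomorphism of $\Gamma$ whose characteristic polynomial has no real root and has
Galois group the symmetric group $\mathfrak{S}_4$. For instance, take the
companion matrix of $t^4+t+1$. Put $V=\Gamma \otimes \rr$. The commutant of $\psi$
in ${\rm End}(V)$ is the algebra $\rr [\psi ]\cong \cc \times \cc$. The set $\Jj$ of
complex structures on $V$ which commute with $\psi$ therefore has four elements.
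Each $J\in \Jj$ makes $V/\Gamma$ into a two-dimensional complex torus $T_J$, on
which $\psi$ acts holomorphically. None of these tori is algebraic (Lemma
\ref{NS}).

Fix one of them, and call it $T$. Define four holomorphic submersions
$f_i:T\times T\rightarrow T$ by
$$
f_1(x,y)=x,\quad f_2(x,y)=y,\quad f_3(x,y)=y-x,\quad f_4(x,y)=y-\psi (x).
$$
Their kernels $Z_1,\ldots ,Z_4$ are the two axes, the diagonal, and the graph of
$\psi$. Since $\psi$ and $\psi -1$ are invertible on $V$, any two of the $Z_i$ meet
transversally in a finite set. Blow up all of these intersection points. The strict
transforms $Z'_i$ of the $Z_i$ are then disjoint, and we blow them up as well. The
result is a compact K\"ahler fourfold
$$
\tau :X\rightarrow T\times T.
$$

\begin{lemma}
\label{lift}
Each $f_i\circ \tau$ lifts to a surjective holomorphic map $g_i:X\rightarrow S$,
where $S$ is the blow-up of $T$ at the origin.
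\end{lemma}
{\em Proof:}
The ideal of the origin pulls back under $f_i$ to the ideal of $Z_i$. After the
points are blown up it becomes $I_{Z'_i}\cdot \Oo (-\sum E_z)$, where the $E_z$ are
the exceptional divisors over those points which lie on $Z_i$. After the second
blow-up it is invertible. The universal property of blowing up gives $g_i$, and
$g_i$ is surjective because $f_i\circ \tau$ is.
\eop

We can now state the result, which will be proved in \S 5.

\begin{theorem}
\label{main}
Let $Y$ be a compact K\"ahler manifold, of any dimension, and let
$\varphi :H^{\ast}(X)\rightarrow H^{\ast}(Y)$ be a ring homomorphism which is
nonzero on $H^8(X)$. Then for some $J\in \Jj$ there is a surjective holomorphic map
$$
h:Y\rightarrow T_J\times T_J.
$$
If $\varphi$ is induced by a continuous map $f:Y\rightarrow X$, then $h$ can be
taken homotopic to $\tau \circ f$. In all cases $Y$ is not projective, and in fact
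$$
\adim Y\leq \dim Y-4.
$$
\end{theorem}

\begin{corollary}
Every compact K\"ahler manifold of dimension $n$ is dominated by a projective
manifold if and only if $n\leq 3$. For $n\geq 4$, the manifold
$X\times \pp ^{n-4}$ is not dominated by any irreducible projective variety of
dimension $n$, smooth or not, and it is not a homotopy retract of any projective
manifold.
\end{corollary}
{\em Proof:}
A compact K\"ahler manifold of dimension at most three has small deformations
which are projective \cite{Kodaira} \cite{Lin}, so it is diffeomorphic to a
projective manifold. Let $n\geq 4$. A dominating variety may be replaced by a
projective resolution. Then either a map of nonzero degree or a retraction
$Y\rightarrow X\times \pp ^{n-4}$ embeds $H^{\ast}(X)$ in $H^{\ast}(Y)$, and this is
excluded by the theorem.
\eop

\begin{corollary}
Let $Z$ be a compact K\"ahler manifold with a surjective holomorphic map to $X$.
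Then any compact K\"ahler manifold with the rational cohomology ring of $Z$ has
algebraic dimension at most $\dim Z-4$. In particular $Z$ does not have the
homotopy type of a projective manifold.
\end{corollary}
{\em Proof:}
By (C), the ring $H^{\ast}(X)$ embeds in $H^{\ast}(Z)$.
\eop

Before the proof we explain why the second relation in (\ref{relations}) is
needed. The argument of \cite{V1} uses the exceptional classes only through their
annihilators in $H^1$. For an embedding of rings, these would at best give an
action of $\psi$ on the Hodge structure {\em generated} by the image of $H^1(T)$,
and that is no obstruction.

Indeed, let $E$ be an elliptic curve. Then $\psi$ acts on the abelian fourfold
$B=E\otimes _{\zz}\Gamma$, and a surjective homomorphism $E\rightarrow \rr /\zz$
gives a $\psi$-equivariant surjection of real tori $B\rightarrow V/\Gamma$. Let $B'$
be the blow-up of $B$ at the origin. The formulas for the $f_i$ define four rational
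maps from $B\times B$ to $B'$; let $Y$ be a projective manifold resolving them. Then
$H^{\ast}(T\times T)$ embeds in $H^{\ast}(Y)$, and the pullback of the exceptional
class of $B'$ by the $i$-th map kills $f_i^{\ast}H^1(T)$. So the first relation in
(\ref{relations}) is satisfied, for all four maps at once, on a projective manifold.

The theorem leaves two things open. It is not a bimeromorphic statement, since $X$
is bimeromorphic to $T\times T$, which is diffeomorphic to an abelian variety. Also,
the proof depends on holomorphic $1$-forms, and I don't know whether every {\em
simply connected} compact K\"ahler manifold is dominated by a projective one.

\heading{The proof}

We keep the notations of \S 4 and prove Theorem \ref{main}. By Poincar\'e duality
every nonzero ideal of $H^{\ast}(X)$ contains $H^8(X)$, so $\varphi$ is injective.
For a positive integer $r$, multiplication by $r^k$ on $H^k(X)$ is a ring
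automorphism. Composing with one of these, we may assume that $\varphi$ takes
$H^1(X,\zz )$ into $H^1(Y,\zz )$. No change is needed if $\varphi =f^{\ast}$. Let
$$
h:Y\rightarrow V/\Gamma \times V/\Gamma
$$
be the harmonic map attached to $\varphi \circ \tau ^{\ast}$. If $\varphi =f^{\ast}$
it is homotopic to $\tau \circ f$. As in Siu's method, we show that $h$ is
holomorphic on an open set and then use analytic continuation.

The map $h^{\ast}=\varphi \circ \tau ^{\ast}$ is nonzero in degree $8$. Hence the
open set $U\subset Y$ on which
$$
dh_y:T_yY\rightarrow V\oplus V
$$
is surjective, is nonempty.

\medskip
\noindent
{\bf Claim:} For each $y\in U$ there is a $J\in \Jj$ such that $dh_y$ is complex
linear for the structure $J\oplus J$.

\medskip
\noindent
{\em Proof:}
For $i=1,\ldots ,4$, consider the ring homomorphism
$$
\varphi _i=\varphi \circ g_i^{\ast}:H^{\ast}(S)\rightarrow H^{\ast}(Y).
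$$
It is injective, by Lemma \ref{lift} and (C). Since $f_i$ is linear, the components
of $d(f_i\circ h)$ are the harmonic forms representing the classes
$\varphi _i(v_1),\ldots ,\varphi _i(v_4)$. They are independent at $y$. By Theorem
\ref{factor}(ii), the kernel $L_i$ of $d(f_i\circ h)_y$ is a complex subspace of
$T_yY$.

In particular $\ker dh_y=L_1\cap L_2$ is a complex subspace. So there is a unique
complex structure $I$ on $V\oplus V$ for which $dh_y$ is complex linear. The
subspaces $dh_y(L_i)$ are stable under $I$. They are
$$
0\oplus V,\qquad V\oplus 0,\qquad \{ (v,v)\} ,\qquad \{ (v,\psi v)\} .
$$
The first two show that $I=J\oplus J'$ for complex structures $J$ and $J'$ on $V$.
The third shows that $J=J'$, and the fourth that $J\psi =\psi J$.
\eop

For $J\in \Jj$, let $U_J\subset U$ be the set of points where $dh$ is complex linear
for $J\oplus J$. These four sets are closed in $U$ and disjoint, and by the claim they
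cover $U$. Therefore they are open. Fix a $J$ for which $U_J$ is nonempty.

Let $\ell$ be a holomorphic $1$-form on $T_J\times T_J$. Then $h^{\ast}\ell$ is
harmonic, so it is the sum of a holomorphic form and an antiholomorphic form. The
antiholomorphic part vanishes on $U_J$, hence on all of $Y$. This shows that
$$
h:Y\rightarrow T_J\times T_J
$$
is holomorphic. Its image is a closed analytic subset containing an open set, so
$h$ is surjective.

It follows that $H^1(T_J)$ is isomorphic to a sub-Hodge structure of $H^1(Y)$. If
$Y$ were projective this Hodge structure would be polarizable, and $T_J$ would be an
abelian surface, contradicting Lemma \ref{NS}.

Finally, for a surjective holomorphic map $Y\rightarrow M$ of compact complex
manifolds one has
$$
\adim Y\leq \adim M+\dim Y-\dim M
$$
(\cite{Ueno}, \S 3). By Lemma \ref{NS}, $\adim (T_J\times T_J)=0$. Hence
$\adim Y\leq \dim Y-4$, and Theorem \ref{main} is proved.
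\eop

\heading{APPENDIX: The tori $T_J$}

The following is due to Voisin (\cite{V1}, \S 1). We include the proof for
completeness.

\begin{lemma}
\label{NS}
For every $J\in \Jj$, the torus $T_J$ has no nonzero rational class of type $(1,1)$.
Every meromorphic function on $T_J$, or on $T_J\times T_J$, is constant.
\end{lemma}
{\em Proof:}
Let $\lambda _1,\ldots ,\lambda _4$ be the eigenvalues of $\psi$. They are distinct
and nonzero. The eigenvalues of $\psi ^{\ast}$ on $H^2(T_J)$ are the six products
$\lambda _i\lambda _j$ with $i<j$, and these are distinct too. Indeed, two products
with a common index are different. If $\lambda _1\lambda _2=\lambda _3\lambda _4$,
then the Galois group gives $\lambda _1\lambda _3=\lambda _2\lambda _4$ and
$\lambda _1\lambda _4=\lambda _2\lambda _3$. This forces
$\lambda _2^2=\lambda _3^2=\lambda _4^2$, which is impossible for three distinct
numbers.

The Galois group permutes the six products transitively. Thus the characteristic
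polynomial of $\psi ^{\ast}$ on $H^2(T_J)$ is irreducible, and $H^2(T_J)$ is a
simple $\qq [\psi ^{\ast}]$-module. The rational classes of type $(1,1)$ form a
submodule. It is a proper one because $H^{2,0}(T_J)\neq 0$, so it is zero.

A curve on a compact K\"ahler surface has a nonzero class. So $T_J$ contains no
curves and has no nonconstant meromorphic functions. A meromorphic function on
$T_J\times T_J$ is then constant along the general fibers of both projections, hence
constant.
\eop

\begin{thebibliography}{99}

\bibitem{BM} E. Bierstone, P. Milman. Canonical desingularization in characteristic
zero by blowing up the maximum strata of a local invariant. {\em Invent. Math.}
{\bf 128} (1997), 207--302.

\bibitem{CT} J. Carlson, D. Toledo. Harmonic mappings of K\"ahler manifolds to
locally symmetric spaces. {\em Publ. Math. IH\'ES} {\bf 69} (1989), 173--201.

\bibitem{Catanese} F. Catanese. Moduli and classification of irregular Kaehler
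manifolds (and algebraic varieties) with Albanese general type fibrations, with an
appendix by A. Beauville. {\em Invent. Math.} {\bf 104} (1991), 263--289.

\bibitem{HW} C. Hacon, P. Wang. Algebraic approximation of minimal K\"ahler
varieties. arXiv:2612.29544.

\bibitem{JL} T. Jiang, J. Li. Projective realizations of K\"ahler groups.
arXiv:2611.39577.

\bibitem{Kodaira} K. Kodaira. On compact analytic surfaces, III. {\em Ann. of Math.}
{\bf 78} (1963), 1--40.

\bibitem{Lin} H.-Y. Lin. Algebraic approximations of compact K\"ahler threefolds.
arXiv:1710.01083.

\bibitem{MSZ} A. Milivojevi\'c, J. Stelzig, L. Zoller. Formality is preserved under
domination. arXiv:2306.12364.

\bibitem{Siu} Y.-T. Siu. The complex-analyticity of harmonic maps and the strong
rigidity of compact K\"ahler manifolds. {\em Ann. of Math.} {\bf 112} (1980),
73--111.

\bibitem{Ueno} K. Ueno. {\em Classification theory of algebraic varieties and compact
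complex spaces.} Lecture Notes in Math. {\bf 439}, Springer (1975).

\bibitem{Vbook} C. Voisin. {\em Hodge theory and complex algebraic geometry, I.}
Cambridge University Press (2002).

\bibitem{V1} C. Voisin. On the homotopy types of compact K\"ahler and complex
projective manifolds. {\em Invent. Math.} {\bf 157} (2004), 329--343.

\bibitem{V2} C. Voisin. On the homotopy types of K\"ahler manifolds and the
birational Kodaira problem. {\em J. Differential Geom.} {\bf 72} (2006), 43--71.

\bibitem{V3} C. Voisin. Hodge structures on cohomology algebras and geometry.
{\em Math. Ann.} {\bf 341} (2008), 39--69.

\bibitem{V4} C. Voisin. Compact K\"ahler manifolds with no projective specialization.
arXiv:2101.01075.

\end{thebibliography}

\end{document}
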